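\documentclass[12pt]{article}
\usepackage{amsmath,amsfonts,amssymb,amsthm}

\DeclareMathOperator{\dv}{div}
\def\A{\mathbb{A}}
\def\Z{\mathbb{Z}}
\def\Q{\mathbb{Q}}
\def\P{\mathbb{P}}
\def\FF{\mathbb{F}}
\def\Fb{\overline{\mathbb{F}}}
\def\OO{\mathcal{O}}
\def\e{\varepsilon}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title{Almost all hypersurfaces over a finite field are algebraically hyperbolic}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

{\it Classification codes:} 14G15, 14J70 (primary), 14G17, 14M10, 13D40 (secondary).

\begin{abstract}
Fix a finite field $\FF_q$ and an integer $n\geq 2$. We prove that, with probability tending to $1$ exponentially fast in $d$, a random hypersurface of degree $d$ in $\P^n_{\FF_q}$ is algebraically hyperbolic over $\Fb_q$, all of its subvarieties are of general type, and its complement has the corresponding logarithmic properties. In particular, over every finite field there are smooth hypersurfaces of every large degree with no rational or elliptic curves. We also show that almost all smooth complete intersections over $\FF_q$ of codimension at least their dimension have ample cotangent bundle. The proof combines Hilbert function estimates with a count over $\FF_q$.
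\end{abstract}

\section{Introduction}

Let $n\geq 2$, let $q$ be a power of a prime $p$, and let $H$ be the hyperplane class of $\P^n$. Choose $F\in\FF_q[X_0,\dots,X_n]_d$ uniformly at random and set $X=V(F)$. We study the subvarieties of $X$ and of its complement, over $\Fb_q$, as $d\to\infty$.

Let $Y$ be a normal projective variety over $\Fb_q$ of positive dimension. A morphism $f\colon Y\to\P^n$ is \emph{generically unramified} if the function field of $Y$ is finite and separable over that of $f(Y)$. Define a divisor on $Y$ by
\[D_f=\begin{cases} f^{-1}(X)_{\mathrm{red}} &\text{if } f(Y)\not\subset X,\\ 0&\text{if } f(Y)\subset X.\end{cases}\]

\begin{theorem}\label{main}
There are a rational number $c>0$ and an integer $d_0$, depending only on $n$ and $p$, such that for $d\geq d_0$ the following holds with probability at least $1-q^{-cd}$. For every $Y$ and every generically unramified $f\colon Y\to\P^n$, the divisor
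\[K_Y+D_f-cd\,f^*H\]
is big. In particular, if $Y$ is a smooth curve of genus $g$, then
\begin{equation}\label{genus}
2g-2+\deg D_f>cd\,\deg f^*H.
\end{equation}
\end{theorem}

Thus $X$ is algebraically hyperbolic in the sense of Demailly \cite{Dem}, and every smooth projective model of a positive-dimensional subvariety of $X$ is of general type. The case $f(Y)\not\subset X$ gives the same conclusions for the pair $(\P^n,X)$.

\begin{corollary}\label{cor}
\begin{itemize}
\item[a)] For fixed $q$, the proportion of smooth hypersurfaces of degree $d$ that satisfy the conclusion of Theorem \ref{main} tends to $1$. In particular, for all large $d$ there is a smooth hypersurface of degree $d$ in $\P^n_{\FF_p}$ that contains no curve over $\Fb_p$ of geometric genus $0$ or $1$.
\item[b)] Suppose that $X$ satisfies that conclusion. Let $\mathcal K\supset\FF_q$ be a global function field and $S$ a finite set of its places. Only finitely many points of $\P^n(\mathcal K)\setminus\P^n(\mathcal K^p)$ lie on $X$ or are $S$-integral with respect to $X$.
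\end{itemize}
\end{corollary}

The same method proves Debarre's ampleness conjecture \cite{Deb} for almost all complete intersections over a given finite field.

\begin{theorem}\label{cot}
Fix a projective variety $M\subset\P^N_{\FF_q}$ of dimension $n$, and integers $e\geq n/2$ and $K\geq1$. There are $c>0$ and $d_0$ with the following property. Let $d_0\leq d\leq d_1,\dots,d_e\leq Kd$, let $F_1,\dots,F_e$ be independent random forms of degrees $d_1,\dots,d_e$, and set $X=M\cap V(F_1,\dots,F_e)$. Outside an event of probability at most $q^{-cd}$, if $X$ is smooth, then $\Omega_X(-\lfloor cd\rfloor)$ is ample.
\end{theorem}

When $M$ is smooth and $e\leq n$, the probability that $X$ is smooth of dimension $n-e$ has a positive limit, by Bucur and Kedlaya \cite[Theorem 1.2]{BK}. So Theorem \ref{cot} applies to a proportion tending to $1$ of the smooth complete intersections.

Over $\mathbb C$, genus bounds and general type statements for very general hypersurfaces are due to Clemens \cite{Cl}, Ein \cite{Ein} and Voisin \cite{Vo}, and in the logarithmic case to Pacienza and Rousseau \cite{PR}. Hyperbolicity on a Zariski open set was proved by Siu \cite{Siu}, Brotbek \cite{Br}, and Brotbek and Deng \cite{BDe}. Debarre's conjecture for general complete intersections was proved by Brotbek and Darondeau \cite{BD} and by Xie \cite{Xie}, whose argument applies in any characteristic.

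In characteristic $p$ there are smooth unirational hypersurfaces of arbitrarily large degree \cite{SK}. The closest earlier result to Theorem \ref{main} is due to Riedl and Woolf \cite{RW}: a general hypersurface of degree $d\geq n+1$ is not uniruled, and a very general one of degree $d\geq 2n-1$ contains no rational curve. The second statement discards countably many closed subsets of the parameter space, so it gives no example over $\Fb_p$. Cadorel \cite{Ca} relates algebraic hyperbolicity over an arbitrary field to base loci of Hasse--Schmidt jet differentials. Note that even a theorem valid on a Zariski open set would not give our results, because a dense open set need not contain any $\FF_q$-point. We know of no earlier proof of the existence statement in Corollary \ref{cor}a for $n\geq3$. On the other hand, our $d_0$ is far larger than the bounds known for generic hypersurfaces.

Here is an outline of the proof for a curve in $X$. Attach to each point $x$ of the curve its $n$-jet $y$. This produces a curve $\Gamma$ in an affine space with coordinates $(x,y)$. It satisfies $n$ equations of degree about $d$ in $x$ and of bounded degree in $y$. If (\ref{genus}) fails, then the degree of $y$ on $\Gamma$ is small compared with $d$ times the degree of $x$. We have to exclude all curves of this kind, and the difficulty is that their degree is unbounded.

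The first step is deterministic. We replace $\Gamma$ by a curve $C$ that satisfies the same equations and a similar inequality, and whose Hilbert function in degree about $d$ is at least a constant times $d\cdot\deg_xC$. The new curve need not consist of the jets of anything. This step uses versions of the Hilbert function bounds of Chardin \cite{Ch} and Chardin--Philippon \cite{CP}, and the argument behind Siu's bigness criterion \cite[Theorem 2.2.15]{Laz}. It also uses a pigeonhole on dimensions familiar from zero estimates \cite{Ph}.

The second step is probabilistic. Since $y$ has small degree on $C$, its coordinates satisfy algebraic relations over $\FF_q[x]$ with few coefficients. These relations confine $C$ to an $n$-dimensional variety chosen from a short list. On such a variety, $n$ independent random equations should have only finitely many solutions. To make our equations independent, we write the dehomogenization of $F$ as
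\[\varphi_0+\sum_{i=0}^n x_1^iG_i^Q,\]
where $Q>n$ is a power of $p$. This is a higher-order form of Poonen's decoupling of partial derivatives \cite[Lemma 2.6]{Po}. As in Slavov \cite[Section 6]{Sl}, we then bound the probability that one equation vanishes on a component cut out by the previous ones in terms of the Hilbert function of that component. The resulting saving outweighs the length of the list.

\section{Notation}

In Sections \ref{hilb}--\ref{count} we work in $\A^r=\A^N\times\A^m$ over $\FF_q$, where $r=N+m$, with coordinates $x=(x_1,\dots,x_N)$ and $y=(y_1,\dots,y_m)$. Unless another field is named, a \emph{variety} is an integral closed subscheme of $\A^r_{\FF_q}$, not necessarily geometrically integral. A \emph{curve} is a variety of dimension $1$.

Intersection numbers are computed on closures in $\P^N\times\P^m$. The two hyperplane classes are $H_x$ and $H_y$, and the \emph{boundary} is the complement of $\A^r$. For a curve $C$, set $\deg_xC=H_x\cdot C$ and $\deg_yC=H_y\cdot C$.

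Let $S(t,s)$ be the space of polynomials of degree at most $t$ in $x$ and at most $s$ in $y$. We identify it with the space of sections of $tH_x+sH_y$. For a variety $V$, let $h_V(t,s)$ be the dimension of the image of $S(t,s)$ in $\FF_q[V]$.

We use B\'ezout's inequality \cite[Example 12.3.1]{Ful} in the following form. The degrees of the components of an intersection of projective varieties add up to at most the product of their degrees. Also, the degrees of the components of a set in $\A^r$ defined by polynomials of degree at most $D$ add up to at most $D^r$. Implied constants never depend on $d$ or $q$.

\section{Estimates for Hilbert functions}\label{hilb}

This section collects three estimates. They are variants of known results, and we prove them in the form that we need.

\subsection{An upper bound}

\begin{lemma}\label{upper}
Let $V$ be an integral projective scheme of dimension $k$ over a field, let $L$ be very ample on $V$, and let $j\geq0$.
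\begin{itemize}
\item[a)] We have $h^0(V,jL)\leq (L^k\cdot V)\binom{j+k}{k}$.
\item[b)] Suppose that $k\geq1$, that $H$ is a globally generated line bundle, and that $u\geq1$. After a purely transcendental field extension, $H$ has a nonzero section $\sigma$ such that $\sigma^uH^0(V,jL-uH)$ has codimension at most
\[u\,(L^{k-1}\cdot H\cdot V)\binom{j+k-1}{k-1}\]
in $H^0(V,jL)$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $\sigma_i$ be a basis of the sections of a globally generated line bundle, and put $\sigma=\sum t_i\sigma_i$ with indeterminates $t_i$. The zero scheme $E$ of $\sigma$, over the field generated by the $t_i$, is integral or empty. Indeed, it is the generic fiber over the $t$-space of the incidence scheme $\{\sum t_i\sigma_i=0\}$, which is a vector bundle over $V$.

Part a) is clear for $k=0$. For $k\geq1$, form $E$ from $L$. We have $H^0(V,-L)=0$ and $h^0(V,iL)-h^0(V,(i-1)L)\leq h^0(E,iL)$. Sum over $0\leq i\leq j$ and use induction on $k$.

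For b), form $E$ from $H$. The codimension is at most $\sum_{i=0}^{u-1}h^0(E,jL-iH)$. Each term is at most $h^0(E,jL)$, since $E$ is integral or empty and $H$ is globally generated. Now apply a) to $E$.
\end{proof}

\subsection{A lower bound for a component of a zero set}

\begin{lemma}\label{lower}
Let $t,s\geq1$, and let $V$ be a $k$-dimensional irreducible component of the zero set of a subset of $S(t,s)$. Then
\[h_V(rt,rs)\geq (tH_x+sH_y)^k\cdot V.\]
\end{lemma}

\begin{proof}
Extend scalars to $\Fb_q$. This preserves $h_V$, and $V$ stays reduced and equidimensional. Then $k$ general members of $S(t,s)$ meet $V$ in a set $Z\subset\A^r$ of $(tH_x+sH_y)^k\cdot V$ distinct points, none of which lies on another component of the given zero set. So the points of $Z$ are isolated zeros of a subspace of $S(t,s)$. They are therefore isolated zeros of $r$ general elements $f_1,\dots,f_r$ of that subspace. It suffices to find, for each $z\in Z$, an element of $S(rt,rs)$ that vanishes at every point of $Z$ except $z$.

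Write $v=(x,y)$, and let $v'$ be a second set of variables. Divided differences give
\[f_i(v)-f_i(v')=\sum_{j=1}^r a_{ij}(v,v')(v_j-v_j'),\]
where $a_{ij}$ lies in $S(t,s)$ as a polynomial in $v$. Set $\Delta=\det(a_{ij})$. Let $R_z$ be the Artinian local ring at $z$ of $\Fb_q[v']/(f_1(v'),\dots,f_r(v'))$.

For $z'\in Z$, Cramer's rule gives $(z'_j-v'_j)\Delta(z',v')=0$ in $R_z$ for every $j$. If $z'\neq z$, one of the factors $z_j'-v_j'$ is a unit, so $\Delta(z',v')=0$ in $R_z$. In contrast, $\Delta(z,v')\neq0$ in $R_z$ by Wiebe's lemma \cite[Corollary 2.3.10]{BH}. That lemma says that if a system of parameters of a regular local ring is expressed in terms of a regular system of parameters, then the determinant of the coefficients generates the socle of the quotient.

Choose a linear functional $\lambda$ on $R_z$ with $\lambda(\Delta(z,v'))=1$. Then $\lambda(\Delta(v,v'))\in S(rt,rs)$ is the required polynomial.
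\end{proof}

\subsection{Comparison of different degrees}

Fix a degree-compatible monomial order on $\FF_q[x]$. For a variety $V$, let $O_V(t)\subset\Z_{\geq0}^N$ be the set of exponents of the standard monomials of degree at most $t$ for the ideal $I(V)\cap\FF_q[x]$. These monomials form a basis of the image of $S(t,0)$ in $\FF_q[V]$. The set $O_V(t)$ is closed under decreasing a coordinate.

\begin{lemma}\label{compare}
For $t,t'\geq1$ and $s\geq0$, we have $h_V(t,s)\leq\lceil t/t'\rceil^N(s+1)^m\,h_V(t',0)$.
\end{lemma}

\begin{proof}
There are at most $(s+1)^m$ monomials in $y$ of degree at most $s$, so $h_V(t,s)\leq(s+1)^mh_V(t,0)$. Let $\lambda=\lceil t/t'\rceil$. Dividing each coordinate by $\lambda$ and rounding down maps $O_V(t)$ to $O_V(t')$, with fibers of size at most $\lambda^N$.
\end{proof}

\section{Reduction to curves with a large Hilbert function}\label{reduce}

We now carry out the deterministic step. It is essential in the following statement that the function $\Phi$ may grow arbitrarily fast.

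\begin{proposition}\label{red}
Fix positive integers $N,m,K$ and a function $\Phi\colon\Z_{>0}\to\Z_{>0}$. There are integers $s^*$ and $d_0$, independent of $q$, such that the following holds for $d\geq d_0$. Let $\Sigma\subset\A^r$ be the zero set of a subset of $S(Kd,K)$, and suppose that $\Sigma$ contains a curve $\Gamma$ with
\[\deg_y\Gamma\leq \frac{d}{s^*}\deg_x\Gamma.\]
Then there are a positive integer $s\leq s^*$ and a curve $C\subset\Sigma$ such that
\begin{equation}\label{thin}
\deg_yC\leq\frac{d}{\Phi(s)}\deg_xC\qquad\text{and}\qquad h_C(sd,s)\geq d\deg_xC.
\end{equation}
\end{proposition}

Either inequality between degrees forces the $x$-degree to be positive, since $H_x+H_y$ is ample. For the proof, define
\[c_0=2(2r)^r,\quad s_0=K,\quad\lambda_i=c_0\Phi(rs_i),\quad s_{i+1}=2r\lambda_is_i,\quad s^*=s_r.\]

\subsection{Choice of a variety containing $\Gamma$}

Let $Z_i$ be the zero set of the elements of $S(s_id,s_i)$ that vanish on $\Gamma$. Then
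\[\Gamma\subset Z_r\subset\dots\subset Z_0\subset\Sigma.\]
Let $k_i$ be the largest dimension of a component of $Z_i$ containing $\Gamma$. Since $r\geq k_0\geq\dots\geq k_r\geq1$, there is an $i<r$ with $k_i=k_{i+1}$. Fix such an $i$, and call this common dimension $k$.

Let $V$ be a $k$-dimensional component of $Z_{i+1}$ containing $\Gamma$. It is also a component of $Z_i$. Moreover, every element of $S(s_{i+1}d,s_{i+1})$ that vanishes on $\Gamma$ vanishes on $V$. Set
\[w=\lfloor d/\lambda_i\rfloor,\qquad L=wH_x+H_y.\]
For large $d$ we have $w\geq d/(2\lambda_i)\geq d/s^*$, so $\deg_y\Gamma\leq w\deg_x\Gamma$.

\begin{lemma}\label{ratio}
We have
\begin{equation}\label{star}
L^k\cdot V\leq c_0w\,(L^{k-1}\cdot H_x\cdot V).
\end{equation}
\end{lemma}

\begin{proof}
Let $j=2\lambda_is_i$. Then $S(s_id,s_i)\subset S(jw,j)$ and $S(rjw,rj)\subset S(s_{i+1}d,s_{i+1})$. By Lemma \ref{lower} and the choice of $V$,
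\[j^k(L^k\cdot V)\leq h_V(rjw,rj)=h_\Gamma(rjw,rj).\]
Let $u=2rjw+1$. The line bundle $rjL-uH_x$ has negative degree on the closure of $\Gamma$. Hence its sections on the closure of $V$ vanish on $\Gamma$, and this remains true after a purely transcendental extension. Lemma \ref{upper}b, applied to $rjL$, now gives
\[h_\Gamma(rjw,rj)\leq u\binom{rj+k-1}{k-1}(L^{k-1}\cdot H_x\cdot V)\leq 3rjw\,(2rj)^{k-1}(L^{k-1}\cdot H_x\cdot V).\]
Divide by $j^k$.
\end{proof}

\subsection{Cutting down to a curve}

Call a variety \emph{admissible} if it is a component of the zero set of a subset of $S(s_id,s_i)$ and satisfies (\ref{star}) with $k$ equal to its dimension. We have just shown that $V$ is admissible.

\begin{lemma}\label{cut}
For large $d$, every admissible variety $W$ of dimension $k\geq2$ contains an admissible variety of dimension $k-1$.
\end{lemma}

\begin{proof}
Let $Z$ be the zero set of which $W$ is a component. We take closures in $\P^N\times\P^m$. Consider the $(k-1)$-dimensional components of the intersections of $\overline W$ with the boundary and with the closures of the other components of $Z$. Let $\mathcal W$ consist of those whose projection to $\P^N$ has positive dimension, together with $\overline W$ itself. The projection of $\overline W$ also has positive dimension, by (\ref{star}). B\'ezout's inequality gives $\#\mathcal W\leq d^{O(1)}$.

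Each member of $\mathcal W$ imposes at least $w+1$ linear conditions on $S(w,1)$. Since $w\geq d/s^*$, we have $\#\mathcal W\cdot q^{-w-1}<1$ for large $d$. So some $R\in S(w,1)$, viewed as a section of $L$, vanishes on no member of $\mathcal W$.

The divisor of $R$ on $\overline W$ is an effective cycle of class $L\cdot\overline W$. By linearity, one of its components $W'$ satisfies (\ref{star}) with $k-1$ in place of $k$. In particular, the projection of $W'$ to $\P^N$ has positive dimension. As $W'\notin\mathcal W$, it lies neither in the boundary nor in the closure of another component of $Z$. Hence $W'\cap\A^r$ is a component of $Z\cap V(R)$. It is admissible because $S(w,1)\subset S(s_id,s_i)$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{red}]
Repeated use of Lemma \ref{cut} gives an admissible curve $C\subset V\subset\Sigma$. Let $s=rs_i$, so that $s\leq s^*$. By (\ref{star}),
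\[\deg_yC\leq c_0w\deg_xC\leq\frac{d}{\Phi(s)}\deg_xC.\]
Lemma \ref{lower} gives $h_C(sd,s)\geq s_id\deg_xC\geq d\deg_xC$.
\end{proof}

\section{Curves satisfying random equations}\label{count}

Fix positive integers $N,m,n,n',K$. Suppose we are given the following data over $\FF_q$:
\begin{itemize}
\item a closed set $M\subset\A^N$ of dimension at most $n$, defined by polynomials of degree at most $K$;
\item a power $Q\leq K$ of $p$, and an integer $\tau$ with $d/K\leq\tau\leq d$;
\item a column vector $a$ of $n$ elements of $S(Kd,K)$;
\item an $n\times n'$ matrix $B$ with entries in $S(K,K)$, which has rank $n$ at every point of $\A^r$.
\end{itemize}
Choose $G_1,\dots,G_{n'}\in S(\tau,0)$ independently and uniformly, and set
\[\Sigma=\{(x,y)\in M\times\A^m\mid a+B\,(G_1^Q,\dots,G_{n'}^Q)^{T}=0\}.\]
Both of our theorems will be deduced from the next statement.

\begin{proposition}\label{key}
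There are $c_1>0$ and $d_0$, depending only on $N,m,n,n',K$, such that for $d\geq d_0$ the following holds with probability at least $1-q^{-c_1d}$. Every curve $\Gamma\subset\Sigma$ over $\Fb_q$ satisfies
\[\deg_y\Gamma\geq c_1d\,\deg_x\Gamma.\]
\end{proposition}

For an integer $s\geq1$, define
\begin{gather*}
\alpha=\frac{1}{(2sK)^N(s+1)^m},\qquad\eta=\frac{\alpha}{32r},\qquad\beta=\frac{\eta^N}{(4s)^N(s+1)^m},\\
\sigma=\lceil4\eta/\beta\rceil,\qquad\Phi(s)=\lceil\sigma/\eta\rceil.
\end{gather*}
The set $\Sigma$ is defined by elements of $S(2Kd,2K)$. Let $s^*$ be given by Proposition \ref{red} for $2K$ and this function $\Phi$.

Until the last step of the proof, we fix $s\leq s^*$ and an integer $l\geq1$. We say that a curve $C\subset M\times\A^m$ has \emph{type $(s,l)$} if it satisfies (\ref{thin}) and $\deg_xC=l$. For such a curve and $1\leq t\leq sd$, Lemma \ref{compare} gives
\begin{equation}\label{hlow}
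h_C(t,0)\geq\Bigl(\frac{t}{2sd}\Bigr)^N\frac{dl}{(s+1)^m}.
\end{equation}
In particular, $h_C(\tau,0)\geq\alpha dl$.

\subsection{A short list of varieties containing the curves of a given type}

\begin{lemma}\label{list}
For large $d$, there is a collection $\mathcal T$ of at most $q^{\alpha dl/2}$ closed subsets of $\A^r$, independent of the $G_i$, with the following properties. Each member is defined by polynomials of degree $O(d)$. Each curve of type $(s,l)$ lies in an irreducible component of dimension at most $n$ of some member.
\end{lemma}

\begin{proof}
Set $\delta=\lfloor\eta d\rfloor$ and $b=\lfloor4\eta dl\rfloor$. For large $d$ we have $\delta\geq\eta d/2$ and $b\geq1$. Let $C$ have type $(s,l)$. By Lemma \ref{upper}a and (\ref{thin}),
\[h_C(\delta,\sigma)\leq2(\delta l+\sigma\deg_yC)\leq4\eta dl,\]
so $h_C(\delta,\sigma)\leq b$. Put $O=O_C(\delta)$. By (\ref{hlow}), we have $\beta dl\leq\#O\leq b$.

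For each $1\leq i\leq m$, list the monomials $x^\gamma y_i^j$ with $\gamma\in O$ and $0\leq j\leq\sigma$ in a fixed order. There are at least $(\sigma+1)\beta dl>b$ of them, and they lie in $S(\delta,\sigma)$. Hence some nonzero linear combination $R_i(x,y_i)$ of the first $b+1$ vanishes on $C$. Define
\[T=(M\times\A^m)\cap V(R_1,\dots,R_m).\]

The monomials $x^\gamma$ with $\gamma\in O$ are linearly independent on $C$. So each $R_i$, as a polynomial in $y_i$, has a coefficient that is nonzero at the generic point of $C$. The projection $T\to M$ is therefore quasi-finite near that point, and every component of $T$ containing $C$ has dimension at most $n$.

It remains to count the sets $T$ that arise. The set $O$ is a connected subset of the lattice $\Z^N$ that contains $0$ and has at most $b$ elements. It is thus the set of points visited by a walk from $0$ with $2b$ steps, pauses being allowed. This leaves at most $(2N+1)^{2b}\leq q^{4Nb}$ possibilities for $O$. Given $O$, there are at most $q^{b+1}\leq q^{2b}$ possibilities for each $R_i$. The total is at most $q^{4rb}\leq q^{16r\eta dl}=q^{\alpha dl/2}$.
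\end{proof}

\subsection{The probability of an excess intersection}

\begin{lemma}\label{excess}
Fix $T\in\mathcal T$. The probability that $\Sigma$ contains a curve of type $(s,l)$ lying in a component of $T$ of dimension at most $n$ is at most $d^{O(1)}q^{-\alpha dl}$.
\end{lemma}

\begin{proof}
Some $n\times n$ minor $\Delta$ of $B$ does not vanish identically on such a curve $C$. There are $O(1)$ minors, so we may fix $\Delta$ and assume that it comes from the first $n$ columns. Condition on $G_{n+1},\dots,G_{n'}$. Multiplying the equations of $\Sigma$ by the adjugate matrix shows that the polynomials
\[E_i=\Delta\,G_i^Q+a_i'\qquad(1\leq i\leq n)\]
vanish on $\Sigma$. Here the $a_i'$ have degree $O(d)$ and do not depend on $G_1,\dots,G_n$.

Let $\mathcal Y_0$ be the set of components of $T$ of dimension at most $n$. Inductively, let $\mathcal Y_i$ be the set of components of $Y\cap V(E_i)$, where $Y$ runs over the members of $\mathcal Y_{i-1}$ on which $E_i$ does not vanish identically. Then $\mathcal Y_i$ depends only on $G_1,\dots,G_i$, and its members have dimension at most $n-i$. By B\'ezout's inequality, $\#\mathcal Y_i\leq d^{O(1)}$.

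The curve $C$ lies in a member of $\mathcal Y_0$ and in no member of $\mathcal Y_n$. So for some $i$ there is a $Y\in\mathcal Y_{i-1}$ containing $C$ on which $E_i$ vanishes identically. This $Y$ satisfies
\begin{equation}\label{Y}
\Delta|_Y\neq0\qquad\text{and}\qquad h_Y(\tau,0)\geq h_C(\tau,0)\geq\alpha dl.
\end{equation}

Now fix $G_1,\dots,G_{i-1}$, and fix $Y\in\mathcal Y_{i-1}$ with $\Delta|_Y\neq0$ and $h_Y(\tau,0)\geq\alpha dl$. If two choices $G_i$ and $G_i'$ both make $E_i$ vanish on $Y$, then $\Delta\,(G_i-G_i')^Q=0$ in the domain $\FF_q[Y]$. Hence $G_i=G_i'$ on $Y$. The probability that $E_i$ vanishes on $Y$ is therefore at most $q^{-h_Y(\tau,0)}\leq q^{-\alpha dl}$. In view of (\ref{Y}), summing over $i$ and $Y$ proves the lemma.
\end{proof}

\begin{proof}[Proof of Proposition \ref{key}]
By Lemmas \ref{list} and \ref{excess}, the probability that $\Sigma$ contains a curve of type $(s,l)$ for some $s\leq s^*$ and $l\geq1$ is at most
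\[\sum_{s\leq s^*}\sum_{l\geq1}d^{O(1)}q^{-\alpha(s)dl/2}.\]
Take $c_1=\min(1/s^*,\alpha(s^*)/4)$. For large $d$, the sum is at most $q^{-c_1d}$.

Outside this event, Proposition \ref{red} shows that every curve $\Gamma\subset\Sigma$ over $\FF_q$ satisfies $\deg_y\Gamma>(d/s^*)\deg_x\Gamma$. The same then holds for curves over $\Fb_q$, because passing to the union of the conjugates multiplies both degrees by the same number.
\end{proof}

\section{Proofs of the main theorems}

We first apply Proposition \ref{key} to the equations satisfied by $n$-jets. We then bound the poles of the jet coordinates in terms of $K_Y+D_f$, and deduce Theorem \ref{main} and its corollary. Theorem \ref{cot} is treated in Section \ref{cotsec}.

\subsection{The equations for jets}\label{jets}

Take $N=n$ and $M=\A^n$, with $x_i=X_i/X_0$, and let $\varphi(x)=F/X_0^d$. For the second group of variables take $y_{ij}$ and $z_j$, where $2\leq i\leq n$ and $1\leq j\leq n$. Thus $m=n^2$. Put
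\[x(\e)=\Bigl(x_1+\e,\ x_2+\sum_jy_{2j}\e^j,\ \dots,\ x_n+\sum_jy_{nj}\e^j\Bigr).\]
Let $\Sigma$ be defined by the coefficients of $\e,\dots,\e^n$ in the congruence
\begin{equation}\label{jeteq}
\varphi(x(\e))\equiv\varphi(x)\Bigl(1+\sum_jz_j\e^j\Bigr)\pmod{\e^{n+1}}.
\end{equation}

Let $Q$ be the least power of $p$ exceeding $n$, and let $\tau=\lfloor(d-n)/Q\rfloor$. Choose $\varphi_0$ of degree at most $d$ and $G_0,\dots,G_n$ of degree at most $\tau$, independently and uniformly. Then
\[\varphi=\varphi_0+\sum_{i=0}^nx_1^iG_i^Q\]
is uniformly distributed. Since $G_i(x(\e))^Q\equiv G_i(x)^Q\pmod{\e^{n+1}}$, for fixed $\varphi_0$ the system (\ref{jeteq}) has the shape considered in Section \ref{count}. The $i$-th column of $B$ lists the coefficients of $\e,\dots,\e^n$ in
\[(x_1+\e)^i-x_1^i\Bigl(1+\sum_jz_j\e^j\Bigr).\]

We check that $B$ has rank $n$ at every point. The powers $(x_1+\e)^i$ with $0\leq i\leq n$ form a basis of the polynomials in $\e$ of degree at most $n$. The linear map $g(\e)\mapsto g(\e)-g(0)(1+\sum z_j\e^j)$ sends this space onto the span of $\e,\dots,\e^n$, as required.

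Apply Proposition \ref{key} with $K=2pn$, once for each ordering of the coordinates $X_0,\dots,X_n$. With probability at least $1-(n+1)!\,q^{-c_1d}$, its conclusion holds for all orderings. We assume from now on that $F$ has this property.

\subsection{The poles of the jet coordinates}

Let $f\colon Y\to\P^n$ be generically unramified, let $k=\dim Y$, and let $\mathcal F$ be the function field of $Y$. Reorder the coordinates so that $X_0$ does not vanish on $f(Y)$ and $dx_1,\dots,dx_k$ is a basis of $\Omega_{\mathcal F/\Fb_q}$. Then $\mathcal F$ is finite separable over $\Fb_q(x_1,\dots,x_k)$. Hence there is a unique $\Fb_q$-algebra homomorphism
\[\theta\colon\mathcal F\to\mathcal F[\e]/(\e^{n+1})\]
that is the identity modulo $\e$, sends $x_1$ to $x_1+\e$, and fixes $x_2,\dots,x_k$.

Define $y_{ij}\in\mathcal F$ by $\theta(x_i)=x_i+\sum_jy_{ij}\e^j$. If $f(Y)\not\subset X$, define $z_j\in\mathcal F$ by $\theta(\varphi(x))=\varphi(x)(1+\sum_jz_j\e^j)$. Otherwise set $z_j=0$. In both cases (\ref{jeteq}) holds, so $(x,y,z)$ is a rational map from $Y$ to $\Sigma$.

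Let $H_0=f^*V(X_0)$ and
\[R=\dv(dx_1\wedge\dots\wedge dx_k)+2nH_0\sim K_Y+2nf^*H.\]
The divisor $R$ is effective, because $X_0^2\,dx_i$ is a regular section of $\Omega_{\P^n}(2)$.

\begin{lemma}\label{poles}
There is a positive integer $c_2$, depending only on $n$, such that the polar divisors of all the $y_{ij}$ and $z_j$ are at most $P=c_2(R+H_0+D_f)$.
\end{lemma}

\begin{proof}
Let $E$ be a prime divisor on $Y$, with local ring $\OO$, valuation $v$ and uniformizer $\pi$. Let $\mu$ be its coefficient in $R+H_0+D_f$. Call an element of $\mathcal F$ \emph{controlled} if its valuation is at least $-\mu$ times a constant depending only on $n$. A polynomial of bounded degree in controlled elements, with constant coefficients, is controlled.

Since $Y$ is normal, it is smooth at the generic point of $E$. Choose \'etale coordinates $t_1,\dots,t_k\in\OO$ there. The associated Hasse derivatives $\partial^\gamma$ preserve $\OO$, and the Taylor expansion $g\mapsto\sum_\gamma(\partial^\gamma g)\,\xi^\gamma$ is a ring homomorphism $\mathcal F\to\mathcal F[[\xi_1,\dots,\xi_k]]$. Writing $g\neq0$ as a unit times an integer power of $\pi$, we obtain
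\begin{equation}\label{logder}
v(\partial^\gamma g/g)\geq-|\gamma|,\qquad\text{and}\qquad v(\partial^\gamma g/g)\geq0\ \text{ if }v(g)=0.
\end{equation}
Either $x_i\in\OO$, or $\mu\geq1$ and $v(x_i)\geq-\mu$. So $\partial^\gamma x_i$ is controlled for $|\gamma|\leq n$. The Jacobian $J=\det(\partial x_i/\partial t_j)_{i,j\leq k}$ satisfies $v(J)\leq\mu$ by the definition of $R$, so $1/J$ is controlled too.

Write $\theta(t_j)=t_j+u_j(\e)$. As $\mathcal F$ is finite separable over $\Fb_q(t_1,\dots,t_k)$, we have
\[\theta(g)=\sum_{|\gamma|\leq n}(\partial^\gamma g)\,u^\gamma\qquad\text{for all }g\in\mathcal F.\]
Apply this to $x_1,\dots,x_k$, whose images under $\theta$ are prescribed, and compare coefficients of $\e^j$. This gives a linear system with determinant $J$ for the coefficients of $\e^j$ in $u_1,\dots,u_k$. Its right-hand side is a polynomial of bounded degree in the $\partial^\gamma x_i$ and the lower coefficients. By induction on $j$, all coefficients of $u_1,\dots,u_k$ are controlled. Hence so are the $y_{ij}$.

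Finally, suppose that $g=\varphi(x)$ is nonzero. Then $1+\sum_jz_j\e^j=\sum_\gamma(\partial^\gamma g/g)u^\gamma$. If $v(g)\neq0$, then $E$ is a component of $H_0$ or of $D_f$, so $\mu\geq1$. By (\ref{logder}), the quotients $\partial^\gamma g/g$ are controlled whether or not $v(g)=0$. Hence so are the $z_j$.
\end{proof}

\subsection{Bigness of the logarithmic canonical divisor}

\begin{proof}[Proof of Theorem \ref{main}]
Let $V\subset\P^n\times\P^m$ be the closure of the image of $(x,y,z)$. It is integral of dimension $k$ over $\Fb_q$. Let $L=H_x+H_y$. The intersection of $V$ with $k-1$ general members of $|L|$ is a union of closures of curves in $\Sigma$. By our assumption on $F$,
\[L^k\cdot V\geq L^{k-1}\cdot H_y\cdot V\geq c_1d\,(L^{k-1}\cdot H_x\cdot V).\]
Let $j\to\infty$, and set $u=\lceil jc_1d/(2n)\rceil$. Since $k\leq n$, Lemma \ref{upper}b and asymptotic Riemann--Roch give
\[h^0(V,jL-uH_x)\geq\frac{j^k}{k!}(L^k\cdot V)\Bigl(1-\frac{k}{2n}\Bigr)-o(j^k)>0.\]

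Take a nonzero section, divide it by the appropriate powers of the two homogenizing coordinates, and pull it back to $Y$. By Lemma \ref{poles}, the resulting rational function $\psi$ satisfies
\[\dv\psi+(j-u)H_0+jP\geq0.\]
Now $P\sim c_2\bigl(K_Y+D_f+(2n+1)f^*H\bigr)$. So $K_Y+D_f-t\,f^*H$ is $\Q$-linearly equivalent to an effective divisor for some rational number
\[t\geq\frac{c_1d}{2nc_2}-2n-2.\]
The divisor $f^*H$ is big, since $f$ is generically finite. Thus $K_Y+D_f-cd\,f^*H$ is big for any positive rational $c\leq c_1/(4nc_2)$, once $d$ is large in terms of $n$ and $p$. For such $c$ and $d$ we also have $(n+1)!\,q^{-c_1d}\leq q^{-cd}$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
By \cite[Theorem 1.1]{Po}, the probability that $X$ is smooth tends to $\zeta_{\P^n}(n+1)^{-1}>0$. This gives the first assertion of a). For the second, take $q=p$ and apply (\ref{genus}) to the normalization of a curve in $X$.

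In b), a point outside $\P^n(\mathcal K^p)$ defines a morphism from the curve of $\mathcal K$ to $\P^n$ with nonzero differential. This morphism is generically unramified. Under either hypothesis, $\deg D_f$ is at most the total degree of $S$. So (\ref{genus}) bounds the height of the point, and $\P^n(\mathcal K)$ has only finitely many points of bounded height.
\end{proof}

\begin{remark}
Apart from the value of $c$, both bounds in Theorem \ref{main} have the right form. A smooth $X$ has $K_X=(d-n-1)H$, so the twist cannot grow faster than linearly in $d$. For $n\geq3$, the hypersurface contains a given $\FF_q$-line with probability $q^{-d-1}$. The separability hypothesis is also needed, since composing with powers of Frobenius increases $\deg f^*H$ without changing $g$ or $\deg D_f$.
\end{remark}

\subsection{Ample cotangent bundles}\label{cotsec}

\begin{proof}[Proof of Theorem \ref{cot}]
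We may assume that $N\geq2$. Fix an ordering of the coordinates, and let $\varphi_j$ be the dehomogenization of $F_j$ with respect to $X_0$. Take $m=N-1$, with variables $y_2,\dots,y_N$. Let $\Sigma\subset(M\cap\A^N)\times\A^m$ be defined by the $2e$ equations
\[\varphi_j=0,\qquad\frac{\partial\varphi_j}{\partial x_1}+\sum_{i=2}^Ny_i\frac{\partial\varphi_j}{\partial x_i}=0\qquad(1\leq j\leq e).\]
Generate $\varphi_j$ as $\varphi_{j,0}+G_j^p+x_1(G_j')^p$. Here $\varphi_{j,0}$ is uniform of degree at most $d_j$, and $G_j,G_j'$ are uniform of degree at most $\lfloor(d-1)/p\rfloor$. The matrix $B$ is then block diagonal, with blocks $\left(\begin{smallmatrix}1&x_1\\0&1\end{smallmatrix}\right)$. Since $\dim M\leq2e$, Proposition \ref{key} applies. Assume that its conclusion holds for every ordering of the coordinates, and that $X$ is smooth.

Let $\zeta$ be the tautological class on the bundle $\P(\Omega_X)$ of rank one quotients. Let $Z\subset\P(\Omega_X)$ be an integral curve over $\Fb_q$. We claim that
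\begin{equation}\label{nef}
(\zeta+2H)\cdot Z\geq c_1d\,(H\cdot Z).
\end{equation}
This is clear if $Z$ lies in a fiber over $X$. Otherwise, reorder the coordinates so that $X_0$ does not vanish on $Z$ and $dx_1$ has nonzero image in $\OO_Z(\zeta)$. The forms $X_0^2\,dx_i$ give sections $\sigma_i$ of $\zeta+2H$ on $Z$, with $\sigma_1\neq0$. The functions $x_i$ and $y_i=\sigma_i/\sigma_1$ define a dominant rational map from $Z$ to a curve $\Gamma\subset\Sigma$. If its degree is $\nu$, then
\[\nu\deg_x\Gamma=H\cdot Z\qquad\text{and}\qquad\nu\deg_y\Gamma\leq(\zeta+2H)\cdot Z.\]
This proves (\ref{nef}).

Thus $\zeta-(c_1d-2)H$ is nef. The class $\zeta+3H$ is ample, because $\Omega_X(2)$ is globally generated. Adding the two, we find that $\zeta-tH$ is ample for $t\leq(c_1d-5)/2$. The theorem follows with $c=c_1/3$.
\end{proof}

\end{document}
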